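\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbE}{\mathbb E}
\newcommand{\dd}{\mathrm d}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\ga}{\gamma}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\newcommand{\cc}{\mathsf c}
\newcommand{\sR}{\mathsf R}
\newcommand{\sN}{\mathsf N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cF}{\mathcal F}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\fg}{\mathfrak g}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
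\newcommand{\bq}{\mathbf q}

\begin{document}

\title[Superdiffusion in an anharmonic lattice field]{The exponents of energy superdiffusion in an anharmonic lattice field with conservative noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study heat transport in the one-dimensional Hamiltonian lattice field of Bernardin and Stoltz, perturbed by random exchanges that conserve volume and energy. For the harmonic potential the energy is known to follow a fractional heat equation of order $3/2$. Nonlinear fluctuating hydrodynamics predicts the same behavior for every even potential at zero tension, but this has been proved only for an anharmonicity that vanishes in the scaling limit. We establish the predicted exponents for a general even potential, at any temperature and any intensity of the noise. Up to powers of $|\log\la|$, the Green--Kubo conductivity at Laplace parameter $\la$ is of order $\la^{-1/2}$, the energy mode of wave number $k$ relaxes at rate $|k|^{3/2}$, and the diffusivity of the volume is bounded. We also show that slowly varying corrections are really present: for the quartic potential the diffusivity of the volume is infinite and the conductivity is $o(\la^{-1/2})$.
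\end{abstract}

\maketitle

\section{Introduction}

In a one-dimensional system that carries sound, long waves are damped very slowly, and the energy they transport is expected to make the thermal conductivity infinite \cite{LLP}. Nonlinear fluctuating hydrodynamics \cite{Sp} sorts such systems into a few universality classes. Even interactions at zero tension should form one of them. In this class sound spreads diffusively, the correlation of the total energy current decays like $t^{-1/2}$, and heat spreads like a L\'evy process of index $3/2$. The theory is not rigorous. Its predictions have been confirmed for \emph{harmonic} systems with a conservative noise, both without boundaries \cite{BBO,JKO,BGJ} and in contact with heat baths \cite{KO,KO2}. These proofs rely on a closed linear equation for the second moments.

One would like to know whether the exponents survive when the interaction is anharmonic and no such equation exists. For the lattice field of Bernardin and Stoltz \cite{BS}, a positive answer was predicted by Spohn and Stoltz \cite{SS}. Bernardin, Gon\c calves, Jara and Simon \cite{BGJS} proved it for a quartic perturbation whose strength tends to zero with the scaling parameter, and the case of a fixed anharmonicity remained open. In the present paper we settle the question of the exponents for general even potentials. We also prove that the predicted pure power laws for the Green--Kubo coefficients are, in general, not exact.

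\subsection*{Model.}
Let $\bbZ_n=\bbZ/n\bbZ$ and let $V$ be an even confining potential. The field $\eta(t)=(\eta_x(t))_{x\in\bbZ_n}$ solves
\begin{equation}\label{flow}
\dot\eta_x=V'(\eta_{x+1})-V'(\eta_{x-1}),
\end{equation}
except that each bond $\{x,x+1\}$ carries an independent Poisson clock of rate $\ga>0$, at whose rings $\eta_x$ and $\eta_{x+1}$ are exchanged. The volume $\sum_x\eta_x$ and the energy $\sum_xV(\eta_x)$ are conserved. For even $n$, with $r_x=\eta_{2x-1}$ and $p_x=\eta_{2x}$, equation \eqref{flow} describes an unpinned chain of oscillators with Hamiltonian $\sum_x(V(p_x)+V(r_x))$. The basic example is the Fermi--Pasta--Ulam--Tsingou potential $V(\eta)=\eta^2/2+b\eta^4/4$ with $b>0$. We start the process from the Gibbs measure with zero tension.

\subsection*{Scaling exponents}
Let $\kappa_n(\la)$ and $D_n(\la)$ be the Laplace transforms of the correlations of the total currents of energy and volume. Let $\cS_n(k,\la)$ be the real part of the Fourier--Laplace transform of the energy correlation function. Put $\La=\log(1/\la)$. Theorems \ref{thm-GK} and \ref{thm-S} state that, uniformly in large $n$,
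\begin{equation}\label{intro1}
\frac{c}{\sqrt{\la\La}}\le\kappa_n(\la)\le\frac{C}{\sqrt\la},\qquad D_n(\la)\le C\La,
\end{equation}
and, for $k^2\le\la$,
\begin{equation}\label{intro2}
\frac{c}{\la+\La^{1/4}|k|^{3/2}}\le\cS_n(k,\la)\le\frac{C}{\la+\La^{-3/4}|k|^{3/2}} .
\end{equation}
Thus, up to logarithms, the energy correlation has the size of the resolvent of $|\Delta|^{3/4}$. No smallness of the anharmonicity is assumed. Theorem \ref{thm-log} shows that if a certain constant $\fg$ is nonzero, as it is for the quartic potential, then
\begin{equation}\label{intro3}
D_n(\la)\ge c\log\La,\qquad \kappa_n(\la)\le\frac{C}{\sqrt{\la\log\La}} .
\end{equation}

\subsection*{Context}
The upper bound on $\kappa_n$ in \eqref{intro1} uses the noise alone, and bounds of this type go back to \cite{BBO}. The difficulty lies in the lower bound. For the exponential potential, which is not even and belongs to another class, Bernardin and Gon\c calves \cite{BG} proved a lower bound of order $\la^{-1/4}$. They used the resolvent method developed by Landim, Quastel, Salmhofer and Yau \cite{LQSY} for the exclusion process. The scaling limits of \cite{BGJS} and \cite{GH} concern regimes in which the harmonic part dominates. To our knowledge, the exponents had not been determined for any fixed anharmonic potential in this model.

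Our argument has a parallel in the method of Komorowski and Olla \cite{KO}, who control the covariance matrix of a harmonic chain in two steps. The first is a balance for the sum of the squares of its entries, in which the Hamiltonian part drops out and the noise produces squared gradients. The second is a resolution of the equation for the matrix. It shows that the heat mode of wave number $k$ is carried by pairs of sound waves with wave numbers of order $|k|^{1/2}$. For an anharmonic potential the covariances are only one level of an infinite hierarchy. We use an analogous balance for the whole hierarchy to bound the errors in an approximate resolution of that level. The resulting inequalities, and the comparison with independent random walks that we use to evaluate them, are those of the resolvent method \cite{LQSY,BG}.

Two obstacles have to be removed. First, the noise conserves $\sum_xa(\eta_x)$ for every function $a$, so it gives no control on the nonlinear part of the force. We use the Hamiltonian part, through Stein's equation \cite{St}, to trade such functions for functions of more sites. The outcome is an algebraic counterpart of the second order Boltzmann--Gibbs principle of \cite{GJ}. Second, this leaves a coupling of sound to heat, which the noise controls only with the loss of a power of $\la$. It reflects the dependence of the speed of sound on the local energy. We cancel it by correcting the distance between two sound waves with the energy that lies between them (Proposition \ref{prop-transport}).

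What remains is a cubic self-interaction of sound. It is marginal in one dimension, and logarithmic corrections due to it are expected on physical grounds \cite{DS}. The bounds $\log\La$ and $\La$ on $D_n$ are the analogues of those proved by Quastel and Valk\'o \cite{QV} for lattice gases with one conservation law. We do not determine the exact powers of the logarithm, and we do not prove a scaling limit. We make no claim about chains with quadratic kinetic energy and momentum exchange, where sound travels in both directions and can be reflected by fluctuations of the energy.

\subsection*{Outline of the paper.}
Section \ref{sec2} contains the definitions and the main results. The balance identity and its consequences are given in Section \ref{sec3}. In Section \ref{sec4} we reduce the nonlinear part of the force and eliminate the coupling to heat. Theorems \ref{thm-GK} and \ref{thm-S} are proved in Section \ref{sec5}, and Theorem \ref{thm-log} in Section \ref{sec6}. Two technical lemmas are proved in Section \ref{sec7}.

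\section{Preliminaries}\label{sec2}

\subsection{Dynamics and the Gibbs measure}
Let $\cF$ be the algebra of smooth functions on $\bbR$ that, together with all their derivatives, have at most polynomial growth.

\begin{assumption}\label{ass}
The potential $V\in\cF$ is real and even, and $\liminf_{\eta\to+\infty}V'(\eta)>0$.
\end{assumption}

The Gibbs measure with temperature $T$ and zero tension is a product of measures proportional to $e^{-V/T}\dd\eta$. Replacing $(V,\ga)$ by $(V/T,\ga/T)$ and rescaling time, we may take $T=1$. Let $\nu$ be the one-site law and $\mu=\nu^{\otimes\bbZ_n}$. We write $\lan\cdot\ran$ for the expectation, and $\lan\cdot,\cdot\ran$ and $\|\cdot\|$ for the scalar product and norm of the complex space $L^2(\mu)$. For $a\in\cF$ let $a_x=a(\eta_x)$. Define
\[
\xi=V',\qquad e=V-\lan V\ran,\qquad \cc=\lan\eta^2\ran^{-1},\qquad \zeta=\eta^2-\lan\eta^2\ran,\qquad w=\xi-\cc\eta .
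\]
Integration by parts gives
\begin{equation}\label{ibp}
\lan\xi a\ran=\lan a'\ran,\qquad a\in\cF .
\end{equation}
In particular $\lan\xi\eta\ran=1$, and the odd function $w$ is orthogonal to $1$, $\eta$ and $e$. Let $\cF_0$ be the set of centered functions in $\cF$, and let $\Pi$ be the orthogonal projection of $\cF_0$ onto the span of $\eta$ and $e$.

For a permutation $\sigma$ of the sites let $f\circ\sigma$ be the function $f$ with its variables permuted, and let $\sigma_x$ be the transposition of $x$ and $x+1$. The generator is $L=A+\ga S$, where
\[
A=\sum_x(\xi_{x+1}-\xi_{x-1})\partial_{\eta_x},\qquad Sf=\sum_x(f\circ\sigma_x-f).
\]
The flow \eqref{flow} is global and preserves $\mu$. Hence $A$ is skew-adjoint, and its domain contains all smooth $f$ with $f,Af\in L^2(\mu)$. The operator $S$ is bounded, symmetric and nonpositive.

\subsection{Currents and correlation functions}
We have
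\begin{equation}\label{currents}
A\eta_x=\xi_{x+1}-\xi_{x-1},\qquad Ae_x=\xi_x\xi_{x+1}-\xi_{x-1}\xi_x .
\end{equation}
The currents produced by the noise are gradients and sum to zero. So the total energy current is $-\sum_x\xi_x\xi_{x+1}$. The total volume current is $-2\sum_x\xi_x$, and after subtracting its conserved part it becomes $-2\sum_xw_x$.

Let $\tau_x$ be the shift, $\tau_xa_y=a_{x+y}$. For a wave number $k\in(2\pi/n)\bbZ$, $|k|\le\pi$, put
\[
[f]=[f]_k=n^{-1/2}\sum_{x\in\bbZ_n}e^{ikx}\tau_xf .
\]
For $h\in L^2(\mu)$ and $\la>0$ define, with $\bbE$ the expectation for the stationary process,
\[
\sR(h)^2=\operatorname{Re}\int_0^\infty e^{-\la t}\,\bbE\big[\bar h(\eta(0))h(\eta(t))\big]\dd t=\operatorname{Re}\lan h,(\la-L)^{-1}h\ran .
\]
The quantities that we study are
\[
\kappa_n(\la)=\sR([\xi_0\xi_1]_0)^2,\qquad D_n(\la)=4\,\sR([w_0]_0)^2,\qquad \cS_n(k,\la)=\sR([e_0]_k)^2 .
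\]
Up to normalization and a constant contribution of the noise, the first two are the Green--Kubo integrals with time cutoff $1/\la$. The third equals $\int_0^\infty e^{-\la t}\sum_x\cos(kx)\,\bbE[e_x(t)e_0(0)]\dd t$.

\subsection{The main results}
Assumption \ref{ass} is in force throughout. Each theorem asserts the existence of $\la_0,c,C>0$, depending only on $V$ and $\ga$, such that the bounds hold for all
\[
0<\la<\la_0,\qquad n\ge\la^{-2}.
\]
They therefore pass to any limit $n\to\infty$. Recall that $\La=\log(1/\la)$.

\begin{theorem}[Green--Kubo coefficients]\label{thm-GK}
We have
\[
c(\la\La)^{-1/2}\le\kappa_n(\la)\le C\la^{-1/2},\qquad D_n(\la)\le C\La .
\]
\end{theorem}

\begin{theorem}[Relaxation of the energy modes]\label{thm-S}
If $k^2\le\la$, then
\[
\frac{c}{\la+\La^{1/4}|k|^{3/2}}\le\cS_n(k,\la)\le\frac{C}{\la+\La^{-3/4}|k|^{3/2}} .
\]
\end{theorem}

The proofs are given in Sections \ref{sec5.2} and \ref{sec5.3}. The next result involves the constant
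\begin{equation}\label{gdef}
\fg=\frac16\lan w\eta^3\ran+\frac{\lan w\eta e\ran^2}{2\cc\lan e^2\ran}.
\end{equation}

\begin{theorem}[Logarithmic corrections]\label{thm-log}
If $\fg\ne0$, then
\[
D_n(\la)\ge c\log\La,\qquad\kappa_n(\la)\le C(\la\log\La)^{-1/2}.
\]
\end{theorem}

The proof is given in Section \ref{sec6}.

\begin{remark}
Suppose that $V'(\eta)/\eta$ is nondecreasing and nonconstant on $(0,\infty)$. The number $\cc\lan w\eta^3\ran$ is the covariance of $\xi/\eta$ and $\eta^2$ under the probability measure $\cc\eta^2\nu(\dd\eta)$, so it is positive. Hence $\fg>0$. This covers $V(\eta)=a\eta^2/2+b\eta^4/4$ for all $a\in\bbR$ and $b>0$, at every temperature.
\end{remark}

\subsection{Polynomials}
A \emph{monomial of degree $m$} is a product $a^1_{x_1}\cdots a^m_{x_m}$ with distinct sites and $a^i\in\cF_0$. Thus the degree counts sites. A \emph{polynomial} is a finite linear combination of monomials and constants. It has \emph{degree at least $m$} if only monomials of degree $\ge m$ occur in it. Polynomials form an algebra that is preserved by $A$ and $S$. Monomials on different sets of sites are orthogonal. More generally, with $\mathfrak h$ the space of centered functions in $L^2(\nu)$, the space $L^2(\mu)$ is the orthogonal sum of the spaces $\mathfrak h^{\otimes B}$, $B\subset\bbZ_n$.

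An \emph{exchange difference} is a polynomial of the form $h-h\circ\sigma$. We denote by $\cR$ the reflection $x\mapsto-x$ of the sites. It commutes with $S$, while $\cR A=-A\cR$ and $\cR[f]_k=[\cR f]_{-k}$. Constants $c,C$ may change from line to line. They never depend on $\la$, $n$, $k$ or the scale $\ell$ introduced below.

\section{A balance identity for the correlations}\label{sec3}

\subsection{The identity and its consequences}
Define the mutually dual norms
\[
\|f\|_+^2=\lan f,(\la-\ga S)f\ran,\qquad\|f\|_-^2=\lan f,(\la-\ga S)^{-1}f\ran .
\]
Note that $\|f\|_-^2\le\la^{-1}\|f\|^2$. Let $u=(\la-L)^{-1}h$. Since $A$ is skew-adjoint,
\begin{equation}\label{balance}
\sR(h)^2=\la\|u\|^2+\frac\ga2\sum_x\|u\circ\sigma_x-u\|^2=\|u\|_+^2 .
\end{equation}
The components of $u$ in the spaces $\mathfrak h^{\otimes B}$ are the Laplace transforms of its many-point correlations, and those with $|B|=2$ play the role of the covariance matrix. So \eqref{balance} is the counterpart, for the entire hierarchy, of the identity of \cite[Proposition 4.1]{KO}. It shows in particular that $\sR$ is a seminorm.

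\begin{proposition}\label{prop-var}
For $h\in L^2(\mu)$ and a polynomial $f$ we have
\begin{gather}
\sR(h)\le\|h\|_-,\qquad\sR(Af)\le\|f\|_+,\label{up}\\
|\lan h,f\ran|\le\sR(h)\big(\|f\|_++\|Af\|_-\big).\label{low}
\end{gather}
\end{proposition}

\begin{proof}
The first bound follows from $\sR(h)^2\le\|h\|_-\|u\|_+$. Since $\lan h,f\ran=\lan u,(\la-\ga S)f\ran+\lan u,Af\ran$, we also get \eqref{low}.

Now let $h=Af$ and $u^*=(\la-L^*)^{-1}h$. Then $\|u^*\|_+^2=\operatorname{Re}\lan h,u^*\ran=\sR(h)^2$ and $A(u+u^*)=(\la-\ga S)(u-u^*)$. Therefore
\[
2\sR(h)^2=\operatorname{Re}\lan Af,u+u^*\ran\le\|f\|_+\|u-u^*\|_+\le2\|f\|_+\sR(h).\qedhere
\]
\end{proof}

It is convenient to use the seminorm
\[
\sN(h)=\inf\big\{\|h-AF\|_-+\|F\|_+:\ F\text{ a polynomial of degree at least }3\big\}.
\]
By \eqref{up} we have $\sR\le\sN$. Applying \eqref{low} to $f-F$, we get
\begin{equation}\label{low2}
|\lan h,f\ran|\le\sR(h)\big(\|f\|_++\sN(Af)\big)\quad\text{if $h$ has no component of degree $\ge3$.}
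\end{equation}

\subsection{Bounds in terms of kernels}
Let $K:\bbZ_n^m\to\mathfrak h^{\otimes m}$ vanish at the points with two equal coordinates, and put $I(K)=\sum_{\bx}K(\bx;\eta_{x_1},\dots,\eta_{x_m})$. Below $\dd\bq$ is the uniform probability measure on the wave vectors of $\bbZ_n^{m-1}$, the norm $|\bq|$ is the maximum norm, and $\hat p(\bq)=\sum_{\by}e^{i\bq\cdot\by}p(\by)$.

\begin{lemma}\label{lem-kernel}
With constants depending only on $m$ and $\ga$,
\begin{equation}\label{kerplus}
\|I(K)\|^2\le C\sum_{\bx}\|K(\bx)\|^2,\qquad\lan I(K),-SI(K)\ran\le C\sum_{x,\bx}\|K(\sigma_x\bx)-K(\bx)\|^2 .
\end{equation}
If $K(x,x+y_2,\dots,x+y_m)=n^{-1/2}e^{ikx}p(\by)$, then
\begin{equation}\label{kerminus}
\|I(K)\|_-^2\le C\int\frac{\|\hat p(\bq)\|^2}{\la+|\bq|^2}\,\dd\bq .
\end{equation}
Finally, if $\sigma$ is a product of $j$ transpositions of neighboring sites, then
\begin{equation}\label{exch}
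\|[h-h\circ\sigma]\|_-\le Cj\|h\| .
\end{equation}
\end{lemma}

The proof is given in Section \ref{sec7.1}. By \eqref{kerplus}, we have $\|I(K)\|_+^2\le C\sum_{\bx}\|K(\bx)\|^2$. By \eqref{kerminus}, a monomial $h$ of degree $m$ satisfies
\begin{equation}\label{mono}
\|[h]\|_-^2\le C\la^{-1/2}\ \text{ if }m=2,\qquad\|[h]\|_-^2\le C\La\ \text{ if }m\ge3,
\end{equation}
uniformly in the positions of its factors. Together with \eqref{up}, this already gives $\kappa_n(\la)\le C\la^{-1/2}$.

\section{Reduction of the nonlinear force}\label{sec4}

\subsection{Local identities}
Modulo the range of $A$, a factor that is orthogonal to the conserved quantities can be traded for terms of higher degree.

\begin{lemma}\label{lem-local}
\begin{itemize}
\item[i)] If $a\in\cF_0$ and $\Pi a=0$, then $a_0=Af+h$, where $f$ and $h$ have degree at least $2$ and depend on the sites $-1,\dots,2$.
\item[ii)] If $a,b\in\cF_0$ and $y\ge5$, then $a_0b_y=(\Pi a)_0(\Pi b)_y+Af+h$. Here $f$ and $h$ are sums of a bounded number of monomials of degree at least $3$, on the sites $-1,\dots,y+2$, whose one-site factors do not depend on $y$.
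\item[iii)] There is $\theta\in\bbR$ such that $w_0=\theta\eta_0e_5+Af+h+h'$. Here $f$ has degree at least $2$, $h$ has degree at least $3$, and $h'$ is a sum of exchange differences. Only the sites $-1,\dots,7$ are involved.
\end{itemize}
\end{lemma}

\begin{proof}
i) The function $\psi(\eta)=e^{V(\eta)}\int_\eta^\infty a(s)e^{-V(s)}\dd s$ solves $\xi\psi-\psi'=a$. Since $a$ is centered, $\psi$ is also equal to $-e^{V(\eta)}\int_{-\infty}^\eta ae^{-V}\dd s$. By Assumption \ref{ass} it has polynomial growth at both ends, and the equation then gives $\psi\in\cF$. By \eqref{ibp},
\[
\lan\psi\ran=\lan a\eta\ran=0,\qquad\lan\psi'\ran=\lan\xi\psi\ran=\lan ae\ran=0 .
\]
Let $\mathsf b=\lan\xi^2\ran=\lan V''\ran>0$. We compute
\begin{align*}
A(\psi_0\xi_1)&=\psi'_0(\xi_1-\xi_{-1})\xi_1+\psi_0V''_1(\xi_2-\xi_0)\\
&=-\mathsf b\,a_0+\psi'_0(\xi^2-\mathsf b)_1-(\xi\psi)_0(V''-\mathsf b)_1-\xi_{-1}\psi'_0\xi_1+\psi_0V''_1\xi_2 .
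\end{align*}
The last four terms have degree at least $2$. This proves i) with $f=-\mathsf b^{-1}\psi_0\xi_1$.

ii) Write $a_0b_y-(\Pi a)_0(\Pi b)_y=(a-\Pi a)_0b_y+(\Pi a)_0(b-\Pi b)_y$. By i), the first summand equals $A(fb_y)-f\,Ab_y+hb_y$. The function $Ab_y=b'_y(\xi_{y+1}-\xi_{y-1})$ has degree at least $1$ and shares no site with $f$. So $fb_y$, $f\,Ab_y$ and $hb_y$ have degree at least $3$. The second summand is treated in the same way, applying i) at the site $y$.

iii) Apply i) to $w$. Then $\psi$ is even, and each monomial of degree $2$ in $h$ has one odd and one even factor. Up to an exchange difference, such a monomial is $a_0b_5$ with $a$ odd and $b$ even. Then $\Pi a$ is a multiple of $\eta$ and $\Pi b$ is a multiple of $e$, and ii) applies.
\end{proof}

From ii), \eqref{exch} and \eqref{mono} we obtain, uniformly in $1\le y\le n/10$,
\begin{equation}\label{pair}
\sN\big([a_0b_y]-[(\Pi a)_0(\Pi b)_y]\big)\le C\sqrt\La .
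\end{equation}

\subsection{Negligible terms}\label{sec4.2}
We shall multiply the local identities by slowly varying factors, and we need a way to count the resulting errors. Put $M=10$. The scale $\ell$ is larger than a fixed constant and at most $n/100$. We work in one of two regimes. Each comes with an envelope $\bar G$, an integer $p_0$ and a tolerance $\cE$:
\[
\begin{array}{lllll}
\text{(I)}&|k|\le\ell^{-3/2},&\bar G(y)=\ell^{-1}1_{[\ell/2,3\ell]}(y),&p_0=0,&\cE=\la\ell+\La/\ell,\\[3pt]
\text{(II)}&k=0,\ \ell\le\la^{-1/4},&\bar G(y)=\dfrac{1_{[50M,3\ell/2]}(y)}{y\log y},&p_0=1,&\cE=\log\log\ell .
\end{array}
\]
Regime (II) is needed only for Theorem \ref{thm-log}. A \emph{profile} is a function $G:\bbZ\to\mathbb C$ such that
\[
|G(y')|\le C\bar G(y),\qquad|G(y')-G(y)|\le C\bar G(y)/y\qquad\text{for }|y'-y|\le2 .
\]

A \emph{spectator of order $p$} is a sum $P=\sum_yP_y$ of polynomials of bounded degree with the following properties. The polynomial $P_y$ depends only on the sites $1,\dots,y+2M$, each of its monomials contains a site within distance $2M$ of $y$, and
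\[
\|P_y\|\le Cy^{p/2}\bar G(y).
\]
The summands $P_y$ and $P_{y'}$ are orthogonal if $|y-y'|>4M$. Hence $\|P\|^2\le C\sum_yy^p\bar G(y)^2$.

A \emph{term} is an expression $[hP]$, where $P$ is a spectator of order $p$ and $h$, the \emph{cluster}, is a fixed centered polynomial on sites that $P$ does not use. We assign to it the order
\begin{itemize}
\item $p+3-m$, if $h$ has degree at least $m\in\{1,2,3\}$; for $m=1$ we require that $P$ have degree at least $2$;
\item $p$, if $h=h'-h'\circ\sigma$ and $\sigma$ fixes the sites of $P$.
\end{itemize}
A term of order at most $p_0$ is called \emph{negligible}. So is its mirror image $\cR[hP]_{-k}$.

\begin{lemma}\label{lem-negl}
Let $T$ be a negligible term. In regime {\rm(I)} we have $\|T\|_-^2\le C\cE$. In regime {\rm(II)} we have $\|T-\cR T\|_-^2\le C\cE$. Moreover, in regime {\rm(II)}, $T-\cR T=[r]$ for a polynomial $r$ of degree at least $2$ on the sites $[-2\ell,2\ell]$, such that
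\begin{equation}\label{far}
\|[r\Psi]\|_-^2\le C\cE\|\Psi\|^2\qquad\text{for every }\ \Psi=\sum_{10\ell\le y\le n/10}\Gamma(y)\eta_y .
\end{equation}
\end{lemma}

The proof is given in Section \ref{sec7.2}.

We write $T\approx T'$ if $T-T'$ is the sum of $AF$ and a bounded number of negligible terms, where $F$ has degree at least $3$ and $\|F\|_+^2\le C\cE$. In regime (II) we allow, in addition, an arbitrary $\cR$-invariant summand, so that $\cR T\approx-T$ there. By Lemma \ref{lem-negl}, the relation $T\approx0$ implies
\begin{equation}\label{approxN}
\sN(T)^2\le C\cE\ \text{ in regime (I)},\qquad\sN(T-\cR T)^2\le C\cE\ \text{ in regime (II)}.
\end{equation}

\subsection{Replacement rules}
Let
\[
X_y=\sum_{z=M}^{y-M}\eta_z,\qquad E_y=\sum_{z=M}^{y-M}e_z .
\]
For local functions $a,b$ and $Z\in\{1,X,E,XE\}$ put
\[
\{a,b\}^Z_G=\Big[a\sum_yG(y)Z_y\,\tau_yb\Big],\qquad\{a,b\}_G=\{a,b\}_G^1 .
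\]
Inside the braces, a one-site function without a subscript is evaluated at the site $0$. Throughout this section
\[
Y=1\ \text{ in regime (I)},\qquad Y=X\ \text{ in regime (II)}.
\]
Thus $\sum_yG(y)Y_y\eta_y$ has order $p_0$ if $G$ is a profile. Each factor $X$ or $E$ raises the order of a spectator by $1$, and replacing a profile by its increment lowers the order by $2$.

A bracket can also be anchored at its right end. It then becomes the mirror image of a bracket with $G(y)$ replaced by $e^{-iky}G(y)$, and this is again a profile. Hence every rule for the left entry has a mirror image for the right entry.

\begin{lemma}\label{lem-rules}
Let $P=\sum_yH(y)Z_yb_y$ be a spectator, with $b\in\cF_0$, and let $a,\tilde a\in\cF_0$.
\begin{itemize}
\item[a)] If $P$ has order $p_0-1$ and $\Pi a=0$, then $[a_0P]\approx0$.
\item[b)] If $P$ has order $p_0$, then $[a_0\tilde a_5P]\approx[(\Pi a)_0(\Pi\tilde a)_5P]$.
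\item[c)] If $G$ is a profile, then $\{w,\eta\}^Y_G\approx\theta\{\eta_0e_5,\eta\}_G^Y$.
\end{itemize}
\end{lemma}

\begin{proof}
Multiply the three identities of Lemma \ref{lem-local} by $P$, taking $P=\sum_yG(y)Y_y\eta_y$ in the third case, and use
\[
[(Af)P]=A[fP]-[f\,AP].
\]
The polynomial $[fP]$ has degree at least $3$, and $\|[fP]\|_+^2\le C\|P\|^2\le C\cE$. The remainders $h$ and $h'$ give negligible terms.

It remains to consider $[f\,AP]$. By \eqref{currents}, $AX_y$ and $AE_y$ consist of currents at the two ends of $[M,y-M]$. So $AP$ is a spectator of the same order as $P$, and it uses only sites $\ge M-1$. This suffices in a), where $f$ has degree at least $2$, and in b), where $f$ has degree at least $3$. In c) we sum by parts:
\[
AP=\sum_y\big(G(y-1)Y_{y-1}-G(y+1)Y_{y+1}\big)\xi_y+\sum_yG(y)(AY_y)\eta_y .
\]
Both sums have order at most $p_0-1$. Since $f$ has degree at least $2$, the term $[f\,AP]$ is negligible.
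\end{proof}

\subsection{Elimination of the coupling to heat}
For a finitely supported function $G$ let
\[
\delta G(y)=G(y+1)-G(y-1),\qquad G_k(y)=(e^{-ik}-1)G(y+1)-(e^{ik}-1)G(y-1).
\]
Summation by parts in both entries gives the exact identity
\begin{equation}\label{sbp}
A\{\eta,\eta\}_G=\{\xi,\eta\}_{\delta G}-\{\eta,\xi\}_{\delta G}+\{\xi,\eta\}_{G_k}.
\end{equation}
In the first two terms the linear part $\cc\eta$ of $\xi$ cancels. For the harmonic potential nothing is left of them. The next proposition deals with what is left in general.

\begin{proposition}\label{prop-transport}
In both regimes, $\{w,\eta\}_G^Y-\{\eta,w\}_G^Y\approx0$ for every profile $G$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem-rules} c) and its mirror image, it suffices to prove that
\[
B:=\{\eta_0e_5,\eta\}_G^Y-\{\eta,\eta_0e_{-5}\}_G^Y\approx0 .
\]
Let $Z=YE$ and $F=\{\eta,\eta\}_G^Z$. Since $\lan\eta e\ran=0$, this polynomial has degree at least $3$. We show that $\|F\|_+^2\le C\cE$ and $AF\approx2\cc B$.

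\emph{The norm of $F$.} We have $\la\|F\|^2\le C\la\sum_yy^{p_0+1}\bar G(y)^2\le C\cE$. The kernels of $F$ are equal to $n^{-1/2}e^{ikx}G(x'-x)$ times the indicator that the inner sites lie in $[x+M,x'-M]$. Fix $x$ and $y=x'-x$. There are $O(y^{p_0+1})$ configurations of the inner sites, and each is moved by a bounded number of transpositions. If the indicator is unchanged, the kernel changes by $O(n^{-1/2}\bar G(y)/y)$. The indicator changes for only $O(y^{p_0})$ configurations. By \eqref{kerplus},
\[
\lan F,-SF\ran\le C\sum_yy^{p_0}\bar G(y)^2\le C\cE .
\]

\emph{The bulk part of $AF$.} We sum by parts as in \eqref{sbp}. The contributions in which $Z$ is unchanged are
\[
\{w,\eta\}^Z_{\delta G}-\{\eta,w\}^Z_{\delta G}+\{\xi,\eta\}^Z_{G_k}.
\]
In the first two the spectator has order $p_0+1-2$, so they are $\approx0$ by Lemma \ref{lem-rules} a). The third occurs only in regime (I), where $|G_k(y)|\le Cy^{-3/2}\bar G(y)$. Its spectator has degree $2$ and order $-2$, so the term is negligible.

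\emph{The boundary part of $AF$.} Write $Z_{x,y}$ for the function $Z$ built on the interval $[x+M,y-M]$. The left end contributes
\begin{multline*}
\Big[\xi_0\sum_y\Big(e^{-ik}G(y+1)(Z_{-1,y}-Z_{0,y})+e^{ik}G(y-1)(Z_{0,y}-Z_{1,y})\Big)\eta_y\Big]\\
+\Big[\eta_0\sum_yG(y)(A^{\rm left}Z_y)\eta_y\Big],
\end{multline*}
where $A^{\rm left}$ retains the currents at the left end of the interval:
\[
A^{\rm left}X_y=-\xi_{M-1}-\xi_M,\qquad A^{\rm left}E_y=-\xi_{M-1}\xi_M .
\]
Replacing $e^{\mp ik}G(y\pm1)$ by $G(y)$ produces terms with a cluster of degree $2$ and a spectator of order at most $p_0-2$, which are negligible. Put
\begin{align*}
h_1&=\xi_0(e_{M-1}+e_M)-\eta_0\xi_{M-1}\xi_M,\\
h_2&=\xi_0(\eta_{M-1}+\eta_M)-\eta_0(\xi_{M-1}+\xi_M),\\
h_3&=\xi_0(\eta_{M-1}+\eta_M)(e_{M-1}+e_M)-\eta_0(\xi_{M-1}+\xi_M)e_M-\eta_0\xi_{M-1}\xi_M\eta_M .
\end{align*}
In regime (I) what remains is $[h_1\sum_yG(y)\eta_y]$. In regime (II), with $X'_y=X_y-\eta_M$ and $E'_y=E_y-e_M$, it is
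\[
\Big[h_1\sum_yG(y)X'_y\eta_y\Big]+\Big[h_2\sum_yG(y)E'_y\eta_y\Big]+\Big[h_3\sum_yG(y)\eta_y\Big].
\]
Here $h_2$ is a sum of two exchange differences, and $h_3$ has degree at least $2$ because $\lan\eta e\ran=\lan\xi e\ran=0$. So the last two terms have order $1$ and are negligible.

The cluster $h_1$ differs from $2\xi_0e_5$ by exchange differences and a monomial of degree $3$. After this replacement we may change $X'$ back to $X$, at the cost of a negligible term. Since $\Pi\xi=\cc\eta$, Lemma \ref{lem-rules} b) shows that in both regimes the contribution of the left end is $\approx2\cc\{\eta_0e_5,\eta\}_G^Y$.

The right end is treated by the mirror image of this computation. As $\cR A=-A\cR$, it gives $-2\cc\{\eta,\eta_0e_{-5}\}_G^Y$. Hence $AF\approx2\cc B$.
\end{proof}

\section{Resolution of the covariances. Proofs of Theorems \ref{thm-GK} and \ref{thm-S}}\label{sec5}

\subsection{The quadratic test function}
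We work in regime (I). Fix a smooth function $\varphi$ on $[0,\infty)$ that is constant on $[0,1]$ and vanishes on $[2,\infty)$. Let $g(y)=\varphi(y/\ell)$ for $y\ge1$, let $g(0)=\varphi(0)/2$, and let $g(y)=0$ for $y<0$. Define
\[
Q=g(0)[\zeta_0]+\sum_{y\ge1}g(y)[\eta_0\eta_y].
\]
It differs from $\{\eta,\eta\}_g$ by a constant. Put
\[
\alpha=g_k(0)=(e^{-ik}-1)\varphi(0),\qquad\beta=\sum_{y\ne0}g_k(y)=-2ik\ell\int_0^\infty\varphi\,\dd u+O(|k|).
\]

\begin{proposition}\label{prop-Q}
If $|k|\le\ell^{-3/2}$, then
\[
\|Q\|_+^2+\sN\big(AQ-\alpha[\xi_0\eta_0]-\cc^{-1}\beta[\xi_0\xi_1]\big)^2\le C\Big(\la\ell+\frac\La\ell+k^2\ell^3\Big).
\]
\end{proposition}

\begin{proof}
The part of $Q$ of degree $2$ has the symmetric kernel $\frac12n^{-1/2}e^{ik\min(x,x')}g(|x-x'|)$. So \eqref{kerplus} gives $\|Q\|_+^2\le C(\la\ell+\ell^{-1}+k^2\ell)$.

Apply \eqref{sbp} with $G=g$, and consider first the two terms with $\delta g$. Their summands with $y=0$ cancel. Since $\delta g(\pm1)=\varphi(0)/2$, the summands with $y=\pm1$ add up to
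\[
\tfrac12\varphi(0)(1-e^{ik})[\xi_0\eta_1-\eta_0\xi_1],
\]
whose norm $\|\cdot\|_-$ is at most $C|k|$ by \eqref{exch}. The restriction $G$ of $\delta g$ to $y\ge2$ is a profile, and it contributes $\{w,\eta\}_G-\{\eta,w\}_G$. By Proposition \ref{prop-transport} and \eqref{approxN}, the square of the seminorm $\sN$ of this expression is at most $C(\la\ell+\La/\ell)$.

The last term in \eqref{sbp} equals
\[
\alpha[\xi_0\eta_0]+\beta[\xi_0\eta_1]+\sum_{y\ne0}p(y)[\xi_0\eta_y],\qquad p(y)=g_k(y)1_{\{y\ne0\}}-\beta1_{\{y=1\}} .
\]
The function $p$ has zero sum. Its primitive is $O(|k|\ell)$ and is supported on $O(\ell)$ sites. By \eqref{kerminus}, the last sum has $\|\cdot\|_-^2\le Ck^2\ell^3$. Finally, \eqref{pair} gives $\sN([\xi_0\eta_1]-\cc^{-1}[\xi_0\xi_1])^2\le C\La$, and $|\beta|^2\le Ck^2\ell^2\le C/\ell$.
\end{proof}

\subsection{Proof of Theorem \ref{thm-GK}}\label{sec5.2}
Let $k=0$. The upper bound on $\kappa_n$ was obtained after \eqref{mono}. For the lower bound take $\varphi(0)=1$. Then $\alpha=\beta=0$ and $\lan[\xi_0\xi_1],Q\ran=\lan\xi\eta\ran^2=1$. By \eqref{low2} and Proposition \ref{prop-Q},
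\[
1\le C\kappa_n(\la)\big(\la\ell+\La/\ell\big).
\]
The choice $\ell=(\La/\la)^{1/2}$ gives the claim.

We turn to $D_n$. By Lemma \ref{lem-local} iii), \eqref{up}, \eqref{exch} and \eqref{mono}, it is enough to show that $\sR([\eta_0e_5])^2\le C\La$. Let $a(y)=(1-\la y)_+1_{\{y\ge3\}}$ and $f=\sum_ya(y)[\eta_0e_y]$. By \eqref{kerplus}, $\|f\|_+^2\le C$. Furthermore,
\[
Af=\sum_y\big(a(y+1)-a(y-1)\big)[\xi_0e_y]+\sum_y\big(a(y)-a(y+1)\big)[\eta_0\xi_y\xi_{y+1}].
\]
The summands with $y\le3$ are $a(3)[\xi_0e_2]+a(4)[\xi_0e_3]$ and two monomials of degree $3$ with bounded coefficients. There are $O(1/\la)$ other summands, with coefficients $O(\la)$. Their sum has $\|\cdot\|^2\le C\la$, and therefore $\|\cdot\|_-^2\le C$. Using \eqref{up}, \eqref{exch}, \eqref{mono} and \eqref{pair} we get
\[
\cc\big(a(3)+a(4)\big)\sR([\eta_0e_5])\le C\sqrt\La .\qquad\qed
\]

\subsection{Proof of Theorem \ref{thm-S}}\label{sec5.3}
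For $k=0$ we have $\cS_n=\lan e^2\ran/\la$. Let $k\ne0$ and
\[
\ell=\La^{1/4}|k|^{-1/2}.
\]
Since $2\pi/n\le|k|\le\la^{1/2}$, for small $\la$ we are in regime (I). The right-hand side in Proposition \ref{prop-Q} is then at most $C(\la\ell+\La/\ell)$.

\emph{The lower bound.} Choose $\varphi$ with $\varphi(0)=0$ and $\int\varphi=1$. Then $\alpha=0$, $|\beta|\ge|k|\ell$, and $Q$ has degree $2$. By \eqref{currents}, $A[e_0]=(1-e^{ik})[\xi_0\xi_1]$. Let
\[
f=[e_0]-\rho Q,\qquad\rho=\cc(1-e^{ik})/\beta,\qquad|\rho|\le C/\ell .
\]
Then $Af=-\rho(AQ-\cc^{-1}\beta[\xi_0\xi_1])$ and $\lan[e_0],f\ran=\lan e^2\ran$. Also $\|[e_0]\|_+^2\le C(\la+k^2)\le C\la$. Thus \eqref{low2} and Proposition \ref{prop-Q} yield
\[
\cS_n(k,\la)^{-1}\le C\big(\la+\La\ell^{-3}\big)=C\big(\la+\La^{1/4}|k|^{3/2}\big).
\]

\emph{The upper bound.} We always have $\cS_n\le\lan e^2\ran/\la$. So it suffices to prove that $\cS_n\le C\La^{3/4}|k|^{-3/2}$ when $\la\le|k|^{3/2}$. Choose $\varphi$ with $\varphi(0)=1$ and $\int\varphi=0$. Now $|\alpha|\ge c|k|$ and $|\beta|\le C|k|$. By \eqref{ibp}, $\lan\xi\eta e\ran=1$. Together with parity, this gives
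\[
\xi\eta=1+\lan e^2\ran^{-1}e+a,\qquad a\in\cF_0,\quad\Pi a=0 .
\]
We have $[1]_k=0$. By Lemma \ref{lem-local} i), \eqref{up} and \eqref{mono}, both $\sR([a_0])^2$ and $\sR([\xi_0\xi_1])^2$ are at most $C\la^{-1/2}\le C/|k|$. Since $\sR(AQ)\le\|Q\|_+$, Proposition \ref{prop-Q} implies
\[
k^2\cS_n(k,\la)\le C\big(\la\ell+\La/\ell+|k|\big)\le C\La^{3/4}|k|^{1/2}.\qquad\qed
\]

\section{The logarithmic corrections. Proof of Theorem \ref{thm-log}}\label{sec6}

In this section $k=0$ and $\fg\neq0$. We work in regime (II) with $\ell=\la^{-\delta}$, where $\delta\in(0,1/4]$ is a constant to be fixed in Section \ref{sec6.2}. So $\cE$ is comparable with $\log\La$.

We say that a polynomial has \emph{mass} at most $\mathfrak m$ if it is a combination of monomials of bounded degree, with factors in a fixed finite subset of $\cF_0$, and the absolute values of its coefficients add up to at most $\mathfrak m$. The word \emph{odd} refers to the map $\eta\mapsto-\eta$, which preserves $\mu$ and commutes with $A$ and $S$.

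\subsection{The cubic test function}

\begin{proposition}\label{prop-cubic}
There are odd polynomials $f$ and $r$ on the sites $[-2\ell,2\ell]$ such that $A[f]=[r]$, the polynomial $r$ has degree at least $2$ and satisfies \eqref{far}, and
\[
|\lan[w_0],[f]\ran|\ge c\log\La,\qquad\|[f]\|_+^2+\|[r]\|_-^2\le C\log\La .
\]
Their mass is at most $\ell^{C_0}$, where $C_0$ does not depend on $\delta$.
\end{proposition}

By \eqref{low}, the proposition gives $D_n(\la)\ge c\log\La$, which is the first assertion of Theorem \ref{thm-log}.

\begin{proof}
Let $\chi:\bbR\to[0,1]$ be smooth, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Put
\[
G(y)=\frac{\chi(y/(100M))\big(1-\chi(2y/\ell)\big)}{y\log y},\qquad g(y)=-\sum_{z>y}G(z).
\]
Then $G$ is a profile and $|g(0)|$ is comparable with $\log\La$. Let $\tilde X_m=\sum_{z=1}^m\eta_z$ and $\tilde E_m=\sum_{z=1}^me_z$. Define
\[
f^\circ=\sum_{m\ge1}\big(G(m+1)-G(m)\big)\Big(\frac{\tilde X_m^3-3m\lan\eta^2\ran\tilde X_m}{6}+\vartheta\tilde X_m\tilde E_m\Big),\qquad\vartheta=\frac{\lan w\eta e\ran}{2\cc\lan e^2\ran}.
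\]

\emph{Norm and scalar product.} The expression in the large parentheses equals
\[
\sum_{z<z'<z''}\eta_z\eta_{z'}\eta_{z''}+\sum_{z\ne z'}\eta_z\big(\tfrac12\zeta+\vartheta e\big)_{z'}+\sum_z\big(\tfrac16\eta^3-\tfrac12\lan\eta^2\ran\eta+\vartheta\eta e\big)_z,
\]
with all indices in $[1,m]$. Since $\sum_m(G(m+1)-G(m))(m-y)_+=g(y)$, a monomial of diameter $y$ enters $[f^\circ]$ with the weight $n^{-1/2}g(y)$. Hence, by \eqref{gdef} and \eqref{kerplus},
\[
\lan[w_0],[f^\circ]\ran=g(0)\fg,\qquad\|[f^\circ]\|_+^2\le C\la\ell^2g(0)^2+C\sum_yy\bar G(y)^2\le C .
\]

\emph{The action of $A$.} By \eqref{currents}, $A\tilde X_m$ and $A\tilde E_m$ are differences of currents at the two ends of $[1,m]$. Also,
\[
\tfrac12\big(\tilde X_m^2-m\lan\eta^2\ran\big)=\sum_{y=1}^m\big(\tilde X_{y-1}\eta_y+\tfrac12\zeta_y\big).
\]
Summing over $m$ we obtain $A[f^\circ]=T-\cR T$, where
\[
T=\Big[(\xi_0+\xi_1)\sum_yG(y)\big(\tilde X_{y-1}\eta_y+\tfrac12\zeta_y+\vartheta e_y\big)\Big]+\vartheta\{\xi_0\xi_1,\eta\}_G .
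\]
We claim that $T\approx0$. Recall that $p_0=1$, so a cluster of degree $2$ with a spectator of order $0$ is negligible. This disposes of the last term.

Split $\tilde X_{y-1}$ into $X_y$ and the two sums over $0<z<M$ and $y-M<z<y$. The second of these sums produces clusters of degree $2$ at the right end. The first produces clusters of degree $2$ at the left end, together with $\xi_1\eta_1=1+(\xi\eta-1)_1$. The constant $1$ contributes a multiple of $[\eta_0]$, which is $\cR$-invariant. Moving one-site clusters from the site $1$ to the site $0$ by exchange differences, we arrive at
\[
T\approx2\{\xi,\eta\}_G^X+\{\xi\eta-1,\eta\}_G+\{\xi,\zeta+2\vartheta e\}_G .
\]
The bracket $\{\eta,\eta\}_G^X$ is $\cR$-invariant. So
\[
2\{\xi,\eta\}^X_G\approx2\{w,\eta\}^X_G\approx\{w,\eta\}_G^X-\{\eta,w\}_G^X\approx0
\]
by Proposition \ref{prop-transport}. In the other two brackets, Lemma \ref{lem-rules} a) and its mirror image allow us to apply $\Pi$ to each entry. Since $\{\eta,e\}_G=\cR\{e,\eta\}_G\approx-\{e,\eta\}_G$, their sum is
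\[
\approx\Big(\frac{\lan\xi\eta e\ran-\cc\lan\zeta e\ran}{\lan e^2\ran}-2\cc\vartheta\Big)\{e,\eta\}_G=0 .
\]
This proves the claim.

\emph{Conclusion.} Thus $T=AF+\sum_iT_i+T'$, with $F$ of degree at least $3$, $\|F\|_+^2\le C\cE$, the $T_i$ negligible, and $\cR T'=T'$. It follows that
\[
A\big([f^\circ]-F-\cR F\big)=\sum_i(T_i-\cR T_i).
\]
Write the function in parentheses as $[f]$, and use Lemma \ref{lem-negl} to write the right-hand side as $[r]$. Since $F$ is orthogonal to $[w_0]$, the stated estimates hold. All the correctors and spectators we have used are sums of monomials from a fixed finite family, over a bounded number of indices ranging in $[-2\ell,2\ell]$, with bounded coefficients. This gives the bound on the mass. Finally, replacing $f$ and $r$ by their odd parts preserves all the conclusions.
\end{proof}

\subsection{The upper bound on the conductivity}\label{sec6.2}
The idea is to multiply $f$ by a distant sound wave. Below $C_1$ denotes constants that do not depend on $\delta$.

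Since $[Af-r]=0$, there is an odd polynomial $W$ on the sites $[-3\ell,3\ell]$, of mass at most $\ell^{C_1}$, such that
\begin{equation}\label{localcurrent}
Af=r+\tau_1W-W .
\end{equation}
Indeed, each monomial of $Af-r$ is the sum of its translate with leftmost site $0$ and a telescoping sum, and these translates add up to zero.

Write $\lan a,h\ran_\Sigma=\sum_x\lan a_xh\ran$. We take the scalar product of \eqref{localcurrent} with $\sum_{|x|\le4\ell}x\eta_x$. Since $r$ has degree at least $2$, the antisymmetry of $A$ and \eqref{currents} give
\begin{equation}\label{Wproj}
\lan\eta,W\ran_\Sigma=2\lan\xi,f\ran_\Sigma .
\end{equation}

Let $\ell_1=\lceil10\ell\rceil$ and $\ell_2=\lceil(\la^{-1}\log\La)^{1/2}\rceil$. Put
\[
\Gamma(y)=(1-y/\ell_2)_+1_{\{y\ge\ell_1\}},\qquad\Psi=\sum_y\Gamma(y)\eta_y,\qquad\nabla\Gamma(y)=\Gamma(y+1)-\Gamma(y).
\]
Then $\|\Psi\|^2\le C\ell_2$ and $\sum_y|\nabla\Gamma(y)|\le2$. By \eqref{localcurrent},
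\begin{equation}\label{AfPsi}
A[f\Psi]=[r\Psi]+\sum_y\nabla\Gamma(y)[W\eta_y]-\sum_y\big(\nabla\Gamma(y)+\nabla\Gamma(y-1)\big)[f\xi_y].
\end{equation}

\emph{The two sums.} They have total mass at most $\ell^{C_1}$. A monomial of degree at least $3$ has $\sR\le C\sqrt\La$ by \eqref{mono}. A monomial of degree $2$ has the form $a_xb_y$, with $a$ odd, $b\in\{\eta,\xi\}$ and $|x|\le3\ell$. By \eqref{exch}, moving $a$ to the origin and $b$ by one site changes it by at most $C\ell$ in the seminorm $\sR$. By \eqref{pair}, we may then replace $a$ by $\cc\lan\eta a\ran\eta$, and $\xi$ by $\cc\eta$. So, up to an error with $\sR\le\ell^{C_1}\sqrt\La$, the contribution of the two sums is $\omega\{\eta,\eta\}_{\nabla\Gamma}$. By \eqref{Wproj},
\[
\omega=\cc\lan\eta,W\ran_\Sigma-2\cc^2\lan\eta,f\ran_\Sigma=2\cc\lan w,f\ran_\Sigma,\qquad\text{so}\quad|\omega|\ge c\log\La .
\]

\emph{The norm of $[f\Psi]$.} We have $\la\|[f\Psi]\|^2\le C\la\ell^{C_1}\ell_2\le C\ell^{C_1}$. Let $\partial h=h\circ\sigma_0-h$. By translation invariance,
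\[
\lan[h],-S[h]\ran=\tfrac12\Big\|\sum_x\partial\tau_xh\Big\|^2 .
\]
Take $h=f\Psi$. For $|x|\le2\ell+1$, the transposition acts only on $\tau_xf$, and $\|\tau_x\Psi-\Psi\|\le C\ell$. For the other $x$ it acts only on $\tau_x\Psi$, and these summands have total mass at most $\ell^{C_1}$. Hence
\[
\sum_x\partial\tau_x(f\Psi)=\Psi\sum_x\partial\tau_xf+O(\ell^{C_1})\quad\text{in }L^2(\mu).
\]
The two factors of the main term are independent. By Proposition \ref{prop-cubic}, we conclude that $\|[f\Psi]\|_+^2\le C\ell_2\log\La+C\ell^{C_1}$.

\emph{Conclusion.} Combining these estimates with \eqref{up}, \eqref{far} and \eqref{AfPsi}, we get
\[
\sR\big(\{\eta,\eta\}_{\nabla\Gamma}\big)^2\le\frac{C\ell_2}{\log\La}+C\ell^{C_1}\La .
\]
On the other hand,
\[
\{\eta,\eta\}_{\nabla\Gamma}=\Gamma(\ell_1)[\eta_0\eta_{\ell_1-1}]-\frac1{\ell_2}\sum_{\ell_1\le y<\ell_2}[\eta_0\eta_y],\qquad\Gamma(\ell_1)\ge\frac12 .
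\]
The second term has $\|\cdot\|_-^2\le C/(\la\ell_2)$. By \eqref{exch} and \eqref{pair}, $[\eta_0\eta_{\ell_1-1}]$ differs from $\cc^{-2}[\xi_0\xi_1]$ by at most $C(\ell+\sqrt\La)$ in the seminorm $\sR$. Therefore
\[
\kappa_n(\la)\le C\Big(\frac{\ell_2}{\log\La}+\frac1{\la\ell_2}+\ell^{C_1}\La\Big).
\]
Fix $\delta\le1/4$ so that $C_1\delta\le1/4$. The right-hand side is then at most $C(\la\log\La)^{-1/2}$. This ends the proof of Theorem \ref{thm-log}.\qed

\section{Proofs of the technical results}\label{sec7}

\subsection{Proof of Lemma \ref{lem-kernel}}\label{sec7.1}
A set of $m$ sites has $m!$ orderings, and this gives the first bound in \eqref{kerplus}. The second follows from it, because $I(K)\circ\sigma_x$ has the kernel $K(\sigma_x\,\cdot)$.

We prove \eqref{kerminus}. Let $U\in L^2(\mu)$. For $\bx$ with distinct coordinates, let $u(\bx)\in\mathfrak h^{\otimes m}$ be the component of $U$ on the set $\{x_1,\dots,x_m\}$, with the variables in the order given by $\bx$. Then $\lan U,I(K)\ran=\sum_{\bx}\lan u(\bx),K(\bx)\ran$. By Bessel's inequality, applied to $U$ and to each $U\circ\sigma_x-U$,
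\begin{equation}\label{bessel}
\la\sum_{\bx}\|u(\bx)\|^2+\sum_{x,\bx}\|u(\sigma_x\bx)-u(\bx)\|^2\le C\|U\|_+^2 .
\end{equation}

We extend $u$ to all of $\bbZ_n^m$. Given $\bx$, place the points $1,\dots,m$ one after another, the $i$-th at the first free site among $x_i,x_i+1,\dots$. Call the result $\pi(\bx)$ and put $\tilde u=u\circ\pi$. The map $\pi$ moves each coordinate by less than $m$, and it fixes the points with distinct coordinates. If $\bx$ and $\bx'$ are neighbors in $\bbZ_n^m$, then $\pi(\bx)$ can be transformed into $\pi(\bx')$ by a bounded number of transpositions $\sigma_x$. Each step is used for a bounded number of pairs $(\bx,\bx')$. Hence \eqref{bessel} implies
\[
\lan\tilde u,(\la-\Delta)\tilde u\ran\le C\|U\|_+^2,
\]
where $\Delta$ is the lattice Laplacian on $\bbZ_n^m$. Since $K$ vanishes wherever $\tilde u$ was newly defined, duality gives
\[
\|I(K)\|_-^2\le C\lan K,(\la-\Delta)^{-1}K\ran .
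\]
We now take the Fourier transform and discard the nonnegative contribution of the first coordinate to the symbol of $-\Delta$. This proves \eqref{kerminus}.

For \eqref{exch}, let $\sigma^{(x)}$ be the translate of $\sigma$ by $x$. Moving the permutation onto $U$, we get
\[
|\lan U,[h-h\circ\sigma]\ran|\le n^{-1/2}\|h\|\sum_x\|U\circ\sigma^{(x)}-U\|\le j\,n^{-1/2}\|h\|\sum_x\|U\circ\sigma_x-U\|\le Cj\|h\|\,\|U\|_+ .\qquad\qed
\]

\subsection{Proof of Lemma \ref{lem-negl}}\label{sec7.2}
By symmetry we may take $T=[hP]$. Suppose first that $h$ is an exchange difference. Then so are $hP$ and $hP\Psi$. Since $\|P\|^2\le C\cE$, all the claims follow from \eqref{exch}, with $r=hP-\cR(hP)$.

Otherwise we may assume, by linearity, that $h$ is a monomial of degree $m'\ge m$, and that all the monomials of $P$ have the same degree $s\ge1$, with $m+s\ge3$. After a bounded translation, $h$ contains the site $0$. Then $T$ is of the form considered in \eqref{kerminus}. Its kernel, which we call $K_0(\by)$, is the product of a point mass in the $m'-1$ remaining coordinates of the cluster and the kernel of $P$.

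Let $I$ be the largest integer with $4^{-I}\ge\la$, and let $\Omega_i=\{|\bq|\le\pi2^{-i}\}$. Then
\begin{equation}\label{dyadic}
\frac1{\la+|\bq|^2}\le C\sum_{i=0}^I4^i1_{\Omega_i}(\bq).
\end{equation}
Since $n\ge2^I$, the integration over $\Omega_i$ in any single coordinate has total weight at most $C2^{-i}$.

\emph{Regime {\rm(I)}.} The kernel of $P$ is supported on $O(\ell^s)$ points. By Plancherel's identity and the Cauchy--Schwarz inequality,
\[
\int_{\Omega_i}\|\hat K_0\|^2\dd\bq\le C2^{-(m-1)i}\min\big\{1,(\ell2^{-i})^s\big\}\|P\|^2 .
\]
As $s\ge3-m\ge0$, each of the $O(\La)$ summands in \eqref{dyadic} contributes at most $C\ell^{3-m}\|P\|^2$. We have $\|P\|^2\le C\ell^{p-1}$ and $p+3-m\le0$. So $\|T\|_-^2\le C\La/\ell$.

\emph{Regime {\rm(II)}.} Let $r=hP-\cR(hP)$. Its kernel is $K_0(\by)-K_0(-\by)$. Split $P=\sum_jP^{(j)}$, where $P^{(j)}$ is the sum of the $P_y$ with $2^j\le y<2^{j+1}$. Let $K_j$ be the corresponding part of $K_0(\by)-K_0(-\by)$. It is supported in $|\by|\le C2^j$ and has zero sum. Hence
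\[
\|\hat K_j(\bq)\|\le C2^j|\bq|\,2^{js/2}\|P^{(j)}\| .
\]
We use this bound for $j\le i$, and Plancherel's identity for the sum over $j>i$. Since $s\ge1$, we obtain
\[
\int_{\Omega_i}\Big\|\sum_j\hat K_j\Big\|^2\dd\bq\le C2^{-(m-1)i}\Big\{\Big(\sum_{j\le i}2^{3(j-i)/2}\|P^{(j)}\|\Big)^2+\sum_{j>i}\|P^{(j)}\|^2\Big\}.
\]
Multiply by $4^i$ and sum over $i$. For the first expression in the braces use Young's convolution inequality, noting that
\[
2^{(3-m)i/2}\,2^{3(j-i)/2}=2^{(3-m)j/2}\,2^{-m(i-j)/2}.
\]
This yields
\[
\|[r]\|_-^2\le C\sum_j(j+1)2^{(3-m)j}\|P^{(j)}\|^2\le C\sum_yy^{p+3-m}\,\bar G(y)^2\log y\le C\log\log\ell,
\]
because $p+3-m\le1$.

Finally, the kernel of $[r\Psi]$ is the product of the kernel of $[r]$ and of $\Gamma$, in one additional coordinate. Discard the wave number of this coordinate from the denominator in \eqref{kerminus}, and integrate it out by Plancherel's identity. The preceding estimate is then multiplied by $C\|\Psi\|^2$, which proves \eqref{far}.\qed

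\end{document}
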